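# An (11/4 + ε)-approximation for Euclidean k-means by balanced rounding

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized polynomial-time $(11/4+\varepsilon)$-approximation for Euclidean $k$-means, with both $k$ and the dimension part of the input. The best previous ratio was $11/3+\varepsilon$. The same rounding improves the ratio for Euclidean $k$-median from $1.71955$ to $1.659$, and for Euclidean facility location from $1.4561$ to $1.429$. The main new ingredient is a rule for closing facilities in iterative randomized rounding that uses directions as well as distances. All proofs can be checked by hand.

## 1. Introduction

We are given clients $\mathcal D\subset\mathbb Q^d$, facilities $F\subset\mathbb Q^d$ and an integer $k$. We seek $S\subseteq F$ with $|S|\le k$ that minimizes
$$\operatorname{cost}(S)=\sum_{j\in\mathcal D}d(j,S)^p ,$$
where $d(\cdot,\cdot)$ is Euclidean distance. The case $p=2$ is *discrete Euclidean $k$-means*, and $p=1$ is *Euclidean $k$-median*. In the usual, *continuous*, $k$-means problem the centers may be anywhere in $\mathbb R^d$.

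### Previous results

| Ratio for Euclidean $k$-means (up to $+\varepsilon$) | Source |
|---|---|
| $9$ | Kanungo et al. [1] |
| $6.357$ | Ahmadian, Norouzi-Fard, Svensson, Ward [2] |
| $6.129$ | Grandoni, Ostrovsky, Rabani, Schulman, Venkat [3] |
| $5.912$ | Cohen-Addad, Esfandiari, Mirrokni, Narayanan [4] |
| $5.83$, then $4$ | Charikar, Cohen-Addad, Gao, Grandoni, Lee, van Wijland [5, 6] |
| $4$ | Byrka, Guo, Hu, Li, Wan, Wang [7] |
| $3+\ln 2\approx3.694$ | Anand et al. [8] |
| $11/3\approx3.667$ | Byrka, Guo, Hu, Li, Shin, Vajanopath, Wan, Wang [9] |
| $\mathbf{11/4=2.75}$ | **this paper** |

The paper [9], from October 2026, also has the best previous ratios for Euclidean $k$-median ($1.71955$) and Euclidean uncapacitated facility location ($1.4561$).

### New results

**Theorem 1.** *For every fixed $\varepsilon>0$ there are randomized polynomial-time algorithms that open at most $k$ centers and, with high probability, achieve ratio*

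* *$11/4+\varepsilon$ for Euclidean $k$-means, discrete or continuous;*
* *$\sqrt{11}/2+\varepsilon$ for Euclidean $k$-median, where $\sqrt{11}/2<1.6584$.*

Both bounds come from one rounding theorem. Throughout, $\alpha=11/4$, $r_+=\max(r,0)$, $r_-=\max(-r,0)$, and $y(U)=\sum_{i\in U}y_i$.

**Theorem 2.** *Let $F$ be a finite family of points of $\mathbb Q^d$, with repetitions allowed. Let $y\in[0,1]^F$ be rational with $y(F)\ge1$, and let $K\in\{1,2,\dots,\infty\}$. In expected polynomial time one can sample a nonempty $S\subseteq F$ with the following properties.*

**(a)** *For every $j\in\mathbb R^d$, every $x$ with $0\le x\le y$ and $x(F)=1$, and $p\in\{1,2\}$,*
$$\mathbb E\, d(j,S)^p\le \alpha^{p/2}\sum_i x_i\,d(i,j)^p .$$

**(b)** *If $K=\infty$, then $\Pr[i\in S]=y_i$ for all $i$.*

**(c)** *If $K<\infty$ and $v=\sum_i y_i(1-y_i)$, then*
$$\mathbb E\,(|S|-y(F))_+\le v/K+\sqrt{(K+2)v}.$$

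**Corollary 3.** *Euclidean uncapacitated facility location has a randomized polynomial-time $1.429$-approximation.*

Theorem 2 gives ratio $11/4$ against the standard LP when $k$ centers are opened in expectation. Theorem 1 compares with the integral optimum. We do not claim a bound on the integrality gap with exactly $k$ centers.

### Method and credit

We use the iterative rounding framework of [7]. Facility $f$ opens at rate $y_f$. Each facility $i$ selects one unit of fractional mass and closes when a facility from that unit opens. The client potential is from [7], and the way we account for its decrease is from [9]. Splitting an opening that closes too much mass also comes from [7, 9].

In those papers, $i$ selects its *nearest* unit. OpenAI's work on metric $k$-median, described in [9, 10], uses a unit that tapers with distance. With such rules the whole unit may lie on one side of $i$, opposite a client of $i$.

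We instead build the unit in stages. Each stage minimizes the mean squared distance from $i$ plus a penalty on the *mean displacement* from $i$. Section 2 proves the inequality behind this rule, and Section 3 proves Theorem 2.

Section 4 gives a short reduction to exactly $k$ centers. It treats well-separated clusters in the spirit of [11, 12], and its deletion step follows Jain and Vazirani [13].

## 2. Balanced distributions

Let $\mathcal Y$ be a finite nonempty family of vectors. A probability distribution $\pi$ on $\mathcal Y$ is **balanced** if it minimizes
$$\mathbb E_\pi|Y|^2+\tfrac12\,|\mathbb E_\pi Y|^2 .$$
This is a convex quadratic program over the simplex.

**Lemma 4.** *Let $Y$ have a balanced distribution on $\mathcal Y$. Let $T$ be any event, possibly depending on $Y$ and on further randomness. Fix a vector $X$ and put $q(Y)=|Y-X|^2-\alpha|X|^2$. Then for every $Z\in\mathcal Y$,*
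$$\mathbb E[q(Y)\mathbf 1_T]\ \le\ \tfrac78\,\mathbb E[|Y|^2\mathbf 1_{T^c}]+\Pr[T]\Big(\tfrac78|Z|^2+q(Z)_+\Big).$$

**Proof.** Put $P=\Pr[T]$ and $Q=1-P$. The case $P=0$ is trivial. The case $P=1$ follows from the case $P<1$ by intersecting $T$ with an independent event whose probability tends to $1$. So assume $0<P<1$, and define
$$A=\mathbb E[Y\mid T],\quad B=\mathbb E[Y\mid T^c],\quad a=\mathbb E[|Y|^2\mid T],\quad b=\mathbb E[|Y|^2\mid T^c].$$
Also put $z=|Z|^2$ and $M=\mathbb EY=PA+QB$. Note that $a\ge|A|^2$ and $b\ge|B|^2$.

The partial derivative of the objective with respect to the probability of a vector $V$ is $|V|^2+\langle M,V\rangle$. By optimality, it is constant on the support of $\pi$ and no smaller elsewhere on $\mathcal Y$. Hence
$$a+\langle M,A\rangle=b+\langle M,B\rangle\le z+\langle M,Z\rangle. \tag{1}$$

We first eliminate $X$. Let $\kappa\ge0$ and $\theta=\kappa/(1+\kappa)$. Since $q(Y)=|Y|^2-2\langle X,Y\rangle-\frac74|X|^2$ and $q(Z)_+\ge\theta q(Z)$,
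$$\begin{aligned}
\mathbb E[q(Y)\mid T]-q(Z)_+
&\le a-\theta z-2\langle X,A-\theta Z\rangle-\tfrac74(1-\theta)|X|^2\\
&\le a-\theta z+\frac{4|A-\theta Z|^2}{7(1-\theta)}\\
&=a+\tfrac47|A|^2+\tfrac47\kappa|A-Z|^2-\tfrac{11}7\theta z .
\end{aligned}$$
It therefore suffices to find $\kappa\ge0$ for which
$$G:=\tfrac78(Qb+Pz)-P\Big(a+\tfrac47|A|^2+\tfrac47\kappa|A-Z|^2-\tfrac{11}7\theta z\Big)\ \ge\ 0 .$$

**Case 1: $P\le 1/2$.** Take $\kappa=0$. Averaging the two equal expressions in (1) with weights $P$ and $Q$ gives
$$Pa+Qb\le z+\langle M,Z\rangle-|M|^2\le\tfrac54z .$$
Thus
$$G\ \ge\ \tfrac7{40}Q(9-4Q)\,b-P\Big[\big(1-\tfrac7{10}P\big)a+\tfrac47|A|^2\Big]. \tag{2}$$

The equality in (1) reads $a=b+Q|B|^2-P|A|^2-(Q-P)\langle A,B\rangle$. With $s=|A|$, it follows that
$$s^2\le a\le g(s):=(1+Q)b+(Q-P)s\sqrt b-Ps^2 .$$
We have the factorization
$$g(s)-s^2=\big((1+Q)\sqrt b-(1+P)s\big)\big(\sqrt b+s\big).$$
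Therefore $s\le s_*:=\frac{1+Q}{1+P}\sqrt b$, and $g(s_*)=s_*^2$.

The function $(1-\frac7{10}P)g(s)+\frac47s^2$ is nondecreasing for $s\ge0$, because $Q\ge P$ and $P<\frac47$. So the bracket in (2) is at most
$$\big(\tfrac{11}7-\tfrac7{10}P\big)s_*^2\le\tfrac7{40}(9-4P)s_*^2 .$$
Consequently,
$$\begin{aligned}
G&\ge\frac{7b}{40(1+P)^2}\Big[Q(9-4Q)(1+P)^2-P(9-4P)(1+Q)^2\Big]\\
&=\frac{7b\,(Q-P)(5-17PQ)}{40(1+P)^2}.
\end{aligned}$$
This is nonnegative because $PQ\le1/4$.

**Case 2: $P>1/2$.** Put $t=P-Q\in(0,1)$, so that $P=\frac{1+t}2$ and $Q=\frac{1-t}2$. Choose
$$\kappa=\frac{1+8t}{10},\qquad \lambda=\frac{6+10t}{15},$$
and abbreviate
$$N=1+\kappa=\frac{11+8t}{10},\qquad \sigma=\lambda+\tfrac25Q=\frac{9+7t}{15},\qquad \mu=\sigma-\tfrac25P=\frac{6+4t}{15}.$$
By (1),
$$G\ \ge\ G-\lambda\big(z-a+\langle M,Z-A\rangle\big)-\tfrac25Q\big(b-a+\langle M,B-A\rangle\big).$$

On the right, $a$ has coefficient $\sigma-P=(3-t)/30>0$, and $b$ has coefficient $19Q/40>0$. We may therefore replace $a$ by $|A|^2$ and $b$ by $|B|^2$. Substituting $M=PA+QB$ then gives
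$$G\ge c_1|A|^2+2c_2\langle A,Z\rangle+c_3|Z|^2+Q\Big(\tfrac N4|B|^2+\langle B,\mu A-\lambda Z\rangle\Big), \tag{3}$$
where
$$\begin{aligned}
c_1&=\sigma(1+P)-P-\tfrac47PN&&=\frac{18-9t+t^2}{210},\\
c_2&=\tfrac47P\kappa-\tfrac12P\lambda&&=\frac{-15-2t+13t^2}{210},\\
c_3&=\tfrac78P-\tfrac47P\kappa+\frac{11P\kappa}{7N}-\lambda&&=\frac{1485+3013t-200t^2-3072t^3}{16800\,N}.
\end{aligned}$$

Completing the square in $B$ shows that the last term of (3) is at least $-\frac QN|\mu A-\lambda Z|^2$. Expanding gives three identities:
$$\begin{aligned}
6300(Nc_1-Q\mu^2)&=e_1+248t^3,& e_1&:=90-33t+265t^2,\\
6300(Nc_2+Q\lambda\mu)&=e_2-248t^3,& e_2&:=9+246t-235t^2,\\
6300(Nc_3-Q\lambda^2)&=e_3+248t^3,& e_3&:=\tfrac{423-369t}8+205t^2 .
\end{aligned}$$
Hence
$$6300\,N\,G\ \ge\ 248t^3|A-Z|^2+e_1|A|^2+2e_2\langle A,Z\rangle+e_3|Z|^2 .$$

We have $e_2\ge0$ on $[0,1]$, and $2\langle A,Z\rangle\ge-\frac43|A|^2-\frac34|Z|^2$. It remains to check that
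$$3e_1-4e_2=234-1083t+1735t^2\quad\text{and}\quad 8e_3-6e_2=369-1845t+3050t^2$$
are nonnegative. Both have negative discriminant, since $1{,}172{,}889<1{,}623{,}960$ and $3{,}404{,}025<4{,}501{,}800$. Thus $G\ge0$. ∎

## 3. Proof of Theorem 2

Discard the facilities with $y_i=0$. The algorithm maintains a set $U$ of *alive* facilities, initially $F$, and a set $S$ of *open* facilities, initially empty. The vector $y$ never changes.

### 3.1 Closing rates

Given $U$ and $i\in U$, we build a vector $\nu_i\in\mathbb R_{\ge0}^U$, starting from zero. Call $f\in U$ *available* while $\nu_i(f)<y_f$. As long as $\nu_i(U)<1$ and some facility is available, perform the following stage:

> Take a balanced distribution $\pi$ on the vectors $f-i$, where $f$ ranges over the available facilities. Increase $\nu_i$ continuously in direction $\pi$ until another facility becomes unavailable or $\nu_i(U)=1$.

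In the first stage we use the point mass at $i$, which is balanced because its objective value is $0$. There are at most $|U|$ stages. At the end,
$$\nu_i(i)=y_i,\qquad \nu_i(f)\le y_f,\qquad \nu_i(U)=\min(1,y(U)).$$
For $0\le u\le\nu_i(U)$, let $\nu_i^u$ be the vector at the moment its total mass equals $u$.

The construction takes polynomial time. Rational convex quadratic programs can be solved exactly in polynomial time [14], and ours depend only on the facility coordinates. The stage lengths solve a triangular linear system whose data are these solutions and $y$, so they also have polynomial bit length.

**Lemma 5.** *Fix $j\in\mathbb R^d$ and $i\in U$, and put $q_i(f)=|f-j|^2-\alpha|i-j|^2$. Let $0\le w_f\le y_f$ for $f\in U$, with $u=w(U)\le1$. Put $\theta_f=w_f/y_f$. Then*
$$\sum_f\nu_i^u(f)\big[\theta_f\,q_i(f)_++(1-\theta_f)\,q_i(f)\big]\ \le\ \sum_fw_f\Big[\tfrac78|f-i|^2+q_i(f)_+\Big].$$

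**Proof.** Write $\nu=\nu_i^u$, and let $\psi(f)$ be the bracket on the right. Put $h_f=w_f-\theta_f\nu(f)\ge0$. Since $w(U)=\nu(U)$,
$$h(U)=\sum_f(1-\theta_f)\nu(f).$$
If $h(U)=0$, then $(1-\theta_f)\nu(f)=0$ and $\theta_f\nu(f)=w_f$ for all $f$, and the claim is immediate.

Otherwise, let $f^*$ minimize $\psi$ among the facilities with $h_f>0$. Then $\nu(f^*)<y_{f^*}$, so $f^*$ was available in every stage that contributes to $\nu$.

Apply Lemma 4 to each such stage, with $X=j-i$ and $Z=f^*-i$. Given the sampled facility $f$, let $T$ occur with probability $1-\theta_f$. Weight each stage by the mass it contributes to $\nu$, and sum. This gives
$$\sum_f\nu(f)(1-\theta_f)q_i(f)\le\tfrac78\sum_f\nu(f)\theta_f|f-i|^2+h(U)\psi(f^*).$$
Now use $h(U)\psi(f^*)\le\sum_fh_f\psi(f)$, and add $\sum_f\nu(f)\theta_fq_i(f)_+$ to both sides. The right side becomes $\sum_f(\theta_f\nu(f)+h_f)\psi(f)=\sum_fw_f\psi(f)$. ∎

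### 3.2 The process

While $U\ne\emptyset$, compute the vectors $\nu_i$ for the current $U$, and put
$$W_f=\sum_{i\in U\setminus\{f\}}\frac{y_i\,\nu_i(f)}{y_f},\qquad n_f=\max\{1,\lceil W_f/K\rceil\}.$$
If $K=\infty$, then $n_f=1$. Perform one of the following events, chosen with probability proportional to its rate.

* **Primary opening of $f\in U$**, with rate $y_f$. Add $f$ to $S$ and remove it from $U$. Remove every other $i\in U$ independently with probability $\nu_i(f)/(n_fy_f)$.
* **Extra opening of $f\in U$**, with rate $(n_f-1)y_f$. Do the same, but leave $f$ in $U$.
* **Expiry of $i\in U$**, with rate $1-\nu_i(U)$. Remove $i$ from $U$.

When $U$ is empty, return $S$.

Openings of $f$ remove $i$ at rate $\nu_i(f)$, and this includes the case $f=i$. So **every alive facility is removed at total rate exactly 1**.

Put $v(U)=\sum_{i\in U}y_i(1-y_i)$. Since $\sum_fy_fW_f=\sum_iy_i(\nu_i(U)-y_i)$,
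$$\sum_fy_fW_f+\sum_iy_i(1-\nu_i(U))=v(U). \tag{4}$$
In particular, extra openings have total rate at most $v(U)/K$. The total rate $\Lambda$ of all events is then at most $|U|+v(U)/K\le2|F|$. In each step, each alive facility is removed with probability $1/\Lambda$. Hence the expected number of steps is at most $2|F|^2$.

### 3.3 The number of open facilities

Let $U_t$ and $\Lambda_t$ be the alive set and the total rate before step $t$. Each facility is removed exactly once, so
$$\mathbb E\sum_t\frac{\mathbf 1[i\in U_t]}{\Lambda_t}=1\quad\text{for all } i,\qquad\text{and hence}\qquad \mathbb E\sum_t\frac{v(U_t)}{\Lambda_t}=v. \tag{5}$$
Thus $i$ has a primary opening with probability $y_i$, which proves (b). Also, the expected number of extra openings is at most $v/K$.

Now let $K<\infty$. The number of primary openings so far, plus $y(U)$, is a bounded martingale that starts at $y(F)$. In an opening of $f$, let $\xi$ be the $y$-mass of the removed facilities other than $f$. The martingale's increment is:

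* $(1-y_f)-\xi$ for a primary opening of $f$;
* $-\xi$ for an extra opening of $f$;
* $-y_i$ for an expiry of $i$.

The variable $\xi$ is a sum of independent $[0,1]$-valued variables, and its mean is $W_f/n_f\le K$. Thus $\mathbb E\xi^2\le(K+1)W_f/n_f$. So $\Lambda$ times the conditional second moment of the increment is at most
$$\sum_fy_f(1-y_f)^2+(K+1)\sum_fy_fW_f+\sum_i(1-\nu_i(U))y_i^2 .$$
By (4), this is at most $(K+2)v(U)$.

By (5), the final number of primary openings has mean $y(F)$ and variance at most $(K+2)v$. Since $|S|$ is at most the total number of openings, (c) follows.

### 3.4 Connection cost

Fix $j$ and $x$ as in (a), and fix $\tau>0$. Write $r_i=|i-j|^2$, so that $q_i(f)=r_f-\alpha r_i$. With $d(j,\emptyset)=\infty$, define
$$\beta=\min\{\tau,d(j,S)^2\},\qquad
\phi_i=\begin{cases}\min(\alpha r_i,\beta)&i\in U,\\ \beta&i\notin U,\end{cases}
\qquad \Phi=\sum_{i\in F}x_i\phi_i .$$
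We show that $\Phi$ is a supermartingale.

Fix the current state and let $J=\{i\in U:\alpha r_i<\beta\}$. Let $w$ equal $x$ on $J$ and zero elsewhere. Put $u=w(J)$ and $\theta_f=w_f/y_f$. For $i\in J$, put $g_i=\beta-\alpha r_i>0$.

An opening of $f$ replaces $\beta$ by $\min(\beta,r_f)$. The change in $\phi_i$ is then:

* $\min(q_i(f),g_i)=\min(q_i(f)_+,g_i)-q_i(f)_-$, if $i\in J$ is removed;
* $-q_i(f)_-$, if $i\in J$ is not removed;
* at most $-(\beta-r_f)_+$, if $i\notin J$.

Dropping nonpositive terms, every opening of $f$ satisfies
$$\Delta\Phi\le\sum_{i\in J\text{ removed}}w_i\min(q_i(f),g_i). \tag{6}$$
If $f\in J$, then $\beta-r_f\ge g_f$, and keeping all terms gives
$$\Delta\Phi\le\sum_{i\in J\text{ removed}}w_i\min(q_i(f)_+,g_i)-\sum_{i\in J}w_i\,q_i(f)_--(1-u)g_f . \tag{7}$$
An expiry of $i$ changes $\Phi$ by $w_ig_i$ if $i\in J$, and by $0$ otherwise.

For each opening of $f$, use (7) with weight $\theta_f$ and (6) with weight $1-\theta_f$. This is valid because $\theta_f=0$ outside $J$. The two nonpositive terms of (7) then receive total rate $n_fy_f\theta_f\ge w_f$. Therefore
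$$\Lambda\,\mathbb E\Delta\Phi\le\sum_{i\in J}w_i\Gamma_i-\sum_{i,f\in J}w_iw_f\,q_i(f)_--(1-u)\sum_{f\in J}w_fg_f, \tag{8}$$
where
$$\Gamma_i=\sum_{f\in U}\nu_i(f)\big[\theta_f\min(q_i(f)_+,g_i)+(1-\theta_f)\min(q_i(f),g_i)\big]+(1-\nu_i(U))g_i .$$

On the part $\nu_i^u$ of $\nu_i$, bound each minimum by its first argument. On the remainder, bound it by $g_i$. Lemma 5 gives
$$\Gamma_i\le\sum_{f\in J}w_f\Big[\tfrac78|f-i|^2+q_i(f)_+\Big]+(1-u)g_i .$$
When we substitute this into (8), the terms involving $g$ cancel, and
$$\Lambda\,\mathbb E\Delta\Phi\le\sum_{i,f\in J}w_iw_f\Big[\tfrac78|f-i|^2+r_f-\tfrac{11}4r_i\Big]
=-\tfrac74\Big|\sum_{i\in J}w_i(i-j)\Big|^2\le0 .$$
The equality uses $|f-i|^2=r_f+r_i-2\langle f-j,i-j\rangle$.

Since $0\le\Phi\le\tau$ and the process ends almost surely, comparing the final and initial potentials yields
$$\mathbb E\min\{\tau,d(j,S)^2\}\le\sum_ix_i\min\{\tau,\alpha r_i\}\qquad\text{for all }\tau>0. \tag{9}$$
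Letting $\tau\to\infty$ proves (a) for $p=2$. It also shows that $S\neq\emptyset$ almost surely, since $y(F)\ge1$ guarantees that an admissible $x$ exists. For $p=1$, integrate (9) using
$$\sqrt r=\tfrac14\int_0^\infty\min(\tau,r)\,\tau^{-3/2}\,d\tau .$$
This completes the proof of Theorem 2. ∎

## 4. Proof of Theorem 1

Consider first the discrete problems. Let $p\in\{1,2\}$, $\rho=\alpha^{p/2}$ and $0<\varepsilon\le1$. We may assume that the facilities are distinct and that $2\le k\le|F|$. For $p=1$, costs are evaluated to sufficient rational precision, at an arbitrarily small loss that we suppress.

We use a polynomial-time $C_0$-approximation for these problems, for an absolute constant $C_0$. By [2], one can take $C_0=7$. Let $L$ be its output, and let $O$ be an optimal solution, of cost $\mathrm{OPT}$. Pad both to size exactly $k$. If $\mathrm{OPT}=0$ then $L$ is optimal, so assume $\mathrm{OPT}>0$.

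### 4.1 Regular centers

Put $\eta=\varepsilon/50$. For $\ell\in L$, define
$$D_\ell=d(\ell,L\setminus\{\ell\}),\qquad B_\ell=\{i\in F:d(i,\ell)\le\eta D_\ell\},\qquad N_\ell=\{j\in\mathcal D:d(j,\ell)\le D_\ell/5\}.$$
Let $H_\ell$ be the open ball of radius $D_\ell/2$ around $\ell$. These balls are pairwise disjoint.

Call $\ell$ *regular* if $H_\ell$ contains exactly one point $o_\ell$ of $O$, and $o_\ell\in B_\ell$. Let $m$ be the number of irregular centers. Exactly $m$ points of $O$ are not of the form $o_\ell$ with $\ell$ regular. Call this set $O'$.

**Lemma 6.**

1. *If $\ell$ is regular and $j\in N_\ell$, then $o_\ell$ is the point of $O$ nearest to $j$.*
2. *If $j\notin N_\ell$ and $i,i'\in B_\ell$, then $d(j,i')^p\le(1+\varepsilon)d(j,i)^p$.*
3. *Some solution with at most $k-\lceil m/6\rceil$ centers costs at most $C_1\mathrm{OPT}$, where $C_1=8(C_0+1)/\eta^2$.*

**Proof.** (1) We have $d(j,o_\ell)\le(\frac15+\eta)D_\ell<\frac3{10}D_\ell$. Every other point of $O$ is at distance at least $\frac3{10}D_\ell$ from $j$.

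(2) The ratio of the two distances is at most $\frac{1+5\eta}{1-5\eta}\le1+\frac29\varepsilon$, whose square is at most $1+\varepsilon$.

(3) Let $L_0=\{\ell\in L:O\cap B_\ell=\emptyset\}$. For $\ell\notin L_0$, the ball $H_\ell$ contains at least one point of $O$, and at least two if $\ell$ is irregular. Hence $(k-|L_0|)+(m-|L_0|)\le k$, that is, $|L_0|\ge m/2$.

Join each $\ell\in L$ to one nearest neighbor in $L$. Every subgraph of this graph has at most as many edges as vertices, so it has a vertex of degree at most $2$. The graph is therefore 3-colorable, and there is an independent set $R\subseteq L_0$ with $|R|\ge m/6$.

Suppose a client $j$ is served in $L$ by $\ell\in R$. The chosen neighbor of $\ell$ lies in $L\setminus R$. Also, $\eta D_\ell<d(\ell,O)\le d(j,L)+d(j,O)$. So
$$d(j,L\setminus R)\le d(j,L)+D_\ell\le\tfrac2\eta\big(d(j,L)+d(j,O)\big).$$
The final bound holds trivially for all other clients. Summing $p$-th powers gives $\operatorname{cost}(L\setminus R)\le C_1\mathrm{OPT}$. ∎

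Put $C_2=8C_0C_1+22$ and $m_0=(120\,C_2/\varepsilon^2)^3$. The algorithm tries every $m\in\{0,\dots,k\}$ and returns the cheapest feasible solution found, including $L$. We analyze the run with the correct $m$.

### 4.2 The case $m\le m_0$

Enumerate the set of irregular centers and the set $O'$. There are at most $|F|^{2m_0}$ choices. Open $O'$. For each regular $\ell$, also open a facility $i\in B_\ell$ that minimizes $\sum_{j\in N_\ell}d(j,i)^p$. This opens at most $k$ centers.

Consider the correct choice. By Lemma 6(1), the clients in $N_\ell$ for a regular $\ell$ pay in total no more than they do in $O$. By Lemma 6(2), every other client pays at most $1+\varepsilon$ times its cost in $O$. The total is at most $(1+\varepsilon)\mathrm{OPT}$.

### 4.3 The case $m>m_0$

**Step 1: solve an LP.** Let $\tilde F$ be the disjoint union of a copy $\tilde F_0$ of $F$ and a copy $\tilde B_\ell$ of each $B_\ell$. Minimize $\sum_{i\in\tilde F,\,j\in\mathcal D}x_{ij}d(i,j)^p$ subject to
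$$\sum_ix_{ij}=1,\qquad 0\le x_{ij}\le y_i\le1,\qquad y(\tilde F)=k,$$
$$y(\tilde F_0)=m,\qquad y(\tilde B_\ell)\le1,\qquad x_{ij}=y_i\ \text{ for } i\in\tilde B_\ell,\ j\in N_\ell .$$
Open $O'$ in $\tilde F_0$, and open $o_\ell$ in $\tilde B_\ell$ for each regular $\ell$. By Lemma 6(1), assigning each client to its nearest center then gives a feasible solution. So the LP value is at most $\mathrm{OPT}$.

**Step 2: merge each small ball.** For each $\ell$ with $y(\tilde B_\ell)>0$, choose $i\in\tilde B_\ell$ with probability $y_i/y(\tilde B_\ell)$. Move all opening mass and all assignment mass in $\tilde B_\ell$ to the chosen facility. The resulting $(x',y')$ satisfies the first line of constraints.

For $j\in N_\ell$, the expected cost of its assignment to $\tilde B_\ell$ is unchanged, because $x_{ij}=y_i$ there. For $j\notin N_\ell$, that cost grows by a factor of at most $1+\varepsilon$, by Lemma 6(2). So the expected cost of $x'$ is at most $(1+\varepsilon)\mathrm{OPT}$. Moreover,
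$$\sum_iy_i'(1-y_i')\le y(\tilde F_0)+\sum_{\ell\in L}\big(1-y(\tilde B_\ell)\big)=2m .$$

**Step 3: round.** Apply Theorem 2 to $y'$ with $K=\lceil m^{1/3}\rceil$, and identify copies with their originals. Call the result $S$, and put $\Delta=(|S|-k)_+$. Then
$$\mathbb E\operatorname{cost}(S)\le(1+\varepsilon)\rho\,\mathrm{OPT},\qquad \mathbb E\Delta\le(2+\sqrt8)\,m^{2/3}\le5m^{2/3}.$$
By Markov's inequality, with probability at least $1-\frac1{1+\varepsilon}-\frac\varepsilon4\ge\frac\varepsilon4$ we have both
$$\operatorname{cost}(S)\le(1+\varepsilon)^2\rho\,\mathrm{OPT}\qquad\text{and}\qquad\Delta\le20\,m^{2/3}/\varepsilon . \tag{10}$$
Assume (10) from now on. In particular, $\operatorname{cost}(S)\le11\,\mathrm{OPT}$.

**Step 4: delete the surplus.** If $\Delta=0$, return $S$. Otherwise, run the $C_0$-approximation with budget $k-\lceil m/6\rceil$ to obtain $L'$. By Lemma 6(3), $\operatorname{cost}(L')\le C_0C_1\mathrm{OPT}$.

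For each point of $L'$ choose a nearest point of $S$, and let $S_0$ be the set of chosen points. The triangle inequality gives $d(j,S_0)\le2d(j,L')+d(j,S)$. Hence
$$\operatorname{cost}(S_0)\le8\operatorname{cost}(L')+2\operatorname{cost}(S)\le C_2\mathrm{OPT}.$$

Assign every client to a nearest point of $S$. The *charge* of $i\in S\setminus S_0$ is the sum of $d(j,S_0)^p$ over the clients assigned to $i$. The charges sum to at most $\operatorname{cost}(S_0)$, and $|S\setminus S_0|\ge\Delta+m/6$.

Delete the $\Delta$ points of $S\setminus S_0$ with the smallest charges, and reassign their clients to $S_0$. Exactly $k$ centers remain. The cost increases by at most
$$\frac{6\Delta}m\,C_2\mathrm{OPT}\le\frac{120\,C_2}{\varepsilon\, m^{1/3}}\,\mathrm{OPT}\le\varepsilon\,\mathrm{OPT}.$$

So one run has ratio at most $(1+\varepsilon)^2\rho+\varepsilon$ with probability at least $\varepsilon/4$. Independent repetition makes the failure probability exponentially small. Aborting runs that are too long makes the running time polynomial in the worst case. Rescaling $\varepsilon$ proves Theorem 1 for the discrete problems.

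### 4.4 Continuous $k$-means

We use the sampling argument of Inaba, Katoh and Imai [15]. Let $s=\lceil1/\varepsilon\rceil$, and let $F$ consist of the centroids of all multisets of $s$ clients.

Let $C$ be a cluster with centroid $c$, and let $\hat c\in F$ be the mean of $s$ independent uniform samples from $C$. Then
$$\mathbb E\sum_{j\in C}|j-\hat c|^2=\sum_{j\in C}|j-c|^2+|C|\,\mathbb E|\hat c-c|^2=\Big(1+\frac1s\Big)\sum_{j\in C}|j-c|^2 .$$
So restricting the centers to the polynomial-size set $F$ loses a factor of at most $1+\varepsilon$. This completes the proof of Theorem 1. ∎

## 5. Proof of Corollary 3

In facility location, each facility has an opening cost, and we minimize the total opening cost plus $\sum_jd(j,S)$. We use the cost-scaling and greedy-augmentation theorem of Charikar–Guha and Mahdian–Ye–Zhang, in the form stated in [10, Section 2]:

> Let a feasible solution of the standard LP have opening cost $F^*$ and connection cost $C^*$, and let $s\ge1$. Suppose an integral solution has opening cost $F'$ and connection cost $C'$ with $sF'+C'\le\gamma_f sF^*+\gamma_cC^*$. Then greedy augmentation finds a solution of cost at most $(\gamma_f+\ln s)F^*+\big(1+\frac{\gamma_c-1}s\big)C^*$.

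Apply Theorem 2 with $K=\infty$ to an optimal LP solution. By (a) and (b), the hypothesis holds in expectation with $(\gamma_f,\gamma_c)=(1,\sqrt{11}/2)$. By Markov's inequality and repetition, it holds with high probability once both factors are multiplied by $1+\varepsilon$.

For $s=1.5354$, both $1+\ln s$ and $1+(\sqrt{11}/2-1)/s$ are below $1.4289$. A sufficiently small $\varepsilon$ gives ratio $1.429$. ∎
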